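\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{proof}{\noindent PROOF.}{\hfill$\Box$\vspace{.5\baselineskip}}

\begin{document}

\title{On pathwise uniqueness for stochastic heat equations and diffusions with interacting square-root coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove pathwise uniqueness for systems of stochastic heat equations with noise coefficients $\sqrt{\gamma_i u_i}$, where each branching rate $\gamma_i$ depends on all the components and the noise has bounded spatial correlation. The dependence may be pointwise if $d\le2$, and through local averages in any dimension. The same method extends the Yamada--Watanabe theorem to non-diagonal stochastic differential equations that degenerate like a square root at the boundary of a domain with corners. This gives pathwise uniqueness for super-Markov chains, catalytic branching networks and Wright--Fisher diffusions, for Swart's equation on the ball with any inward drift, and for the Wishart equation in the range where it hits the boundary.
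\end{abstract}

\section{Introduction}

Suppose that several populations diffuse and branch, and that the branching rate of each depends on the densities of all of them. Does the noise determine the populations? In other words, is pathwise uniqueness valid for the system
\begin{equation}\label{motiv}
\frac{\partial}{\partial t}u_i=\frac12\Delta u_i+b_i(u)+\sqrt{\gamma_i(u)\,u_i}\;\dot W_i,\qquad u=(u_1,\dots,u_n)\,?
\end{equation}
Interactive branching rates were the stated motivation of Mytnik, Perkins and Sturm \cite{MPS06}, who hoped that a pathwise argument would be more robust than duality. For a single equation, and noise with a bounded correlation kernel, they proved pathwise uniqueness under the condition of Yamada and Watanabe \cite{YW71}. This extended a result of Viot \cite{V76}. They also treated singular kernels under a stronger H\"older condition, which was later weakened by Rippl and Sturm \cite{RS13}.

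For space-time white noise the critical H\"older exponent is $3/4$ \cite{MP11,MMP14,LXY26a}. Li and Sun \cite{LS26} have shown that pathwise uniqueness fails for the square root even among non-negative solutions, and uniqueness in law with a density-dependent rate is studied in \cite{LXY26b}. So one can only expect a positive answer for (\ref{motiv}) when the noise is colored.

The pathwise uniqueness theorems just mentioned all use the \emph{diagonal form} of the equation: the noise coefficient of a coordinate is a function of that coordinate alone. System (\ref{motiv}) does not have this form, and the difficulty is already present when there is no spatial variable. For
\begin{equation}\label{smc}
dX_i=b_i(X)\,dt+\sqrt{\gamma_i(X)X_i}\;dB_i,\qquad X\in\IR_+^n,
\end{equation}
uniqueness in law was proved by Athreya, Barlow, Bass and Perkins \cite{ABBP02} and by Bass and Perkins \cite{BP03}. Dawson and Perkins \cite{DP06} did the same for catalytic networks. To our knowledge pathwise uniqueness for (\ref{smc}) was not known, even for general smooth positive $\gamma_i$. The closest recent work is that of Xiong and Xu \cite{XX26}, who study pathwise uniqueness for cyclically catalytic diffusions through Malliavin compactness.

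Two other equations show the same obstruction. For
\begin{equation}\label{ball}
dX=-cX\,dt+\sqrt{2(1-|X|^2)}\;dB,\qquad |X|\le1,
\end{equation}
Swart \cite{Sw02} proved pathwise uniqueness when $c\ge1$, and DeBlassie \cite{DeB04} when $c>2(\sqrt2-1)$; see also \cite{LP17}. For the Wishart equation on non-negative definite $n\times n$ matrices,
\begin{equation}\label{wishart}
dX=\sqrt X\,dB+dB^{T}\sqrt X+\mu I\,dt,
\end{equation}
Bru \cite{B91} obtained strong solutions for $\mu\ge n+1$, when the boundary is not hit. For $n-1<\mu<n+1$ she obtained uniqueness in law. Graczyk and Ma{\l}ecki \cite{GM13} proved pathwise uniqueness for the associated equations for eigenvalues and eigenvectors.

We give a version of the Yamada--Watanabe argument that does not need the diagonal form, and which applies to all of these equations. We begin with the heat equation, in the form
\begin{equation}\label{spde}
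\frac{\partial}{\partial t}u_i=\frac{a_i}2\Delta u_i+b_i(u,\rho*u)+g_i(u,\rho*u)\sqrt{u_i}\;\dot W_i,\qquad x\in\IR^d,\quad i=1,\dots,n.
\end{equation}
Here $a_i>0$, and $\rho\ge0$ is a bounded measurable function with compact support. The functions $b_i,g_i:\IR_+^n\times\IR_+^n\to\IR$ are locally Lipschitz, and $g_i^2$ is the branching rate. The $W_i$ are Gaussian martingale measures \cite{W86} for a common filtration. They are white in time and may be correlated with each other. We assume that $W_i$ has a bounded correlation kernel $k_i$, so that $\int_0^t\!\int f_r(x)W_i(dx\,dr)$ has quadratic variation $\int_0^t\|f_r\|_{k_i}^2dr$, where
\begin{equation}\label{knorm}
\|f\|_{k_i}^2=\iint f(x)k_i(x,y)f(y)\,dx\,dy\le\|k_i\|_\infty\|f\|_1^2 .
\end{equation}
All filtrations satisfy the usual conditions.

Let $p_t$ be the heat kernel and put $S^i_tf=p_{a_it}*f$. A \emph{solution} of (\ref{spde}) is a non-negative adapted process with paths in $C(\IR_+,C_b(\IR^d)^n)$ such that
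\begin{align}
u_i(t,x)={}&S^i_tu_i(0)(x)+\int_0^tS^i_{t-r}\big[b_i(u_r,\rho*u_r)\big](x)\,dr\nonumber\\
&+\int_0^t\!\!\int p_{a_i(t-r)}(x-y)\big[g_i(u_r,\rho*u_r)\sqrt{u_i(r)}\,\big](y)\,W_i(dy\,dr).\label{mild}
\end{align}
This class includes the spatially periodic solutions and the rapidly decreasing ones. By the stochastic Fubini theorem a solution also satisfies (\ref{spde}) in the sense of distributions. We consider two hypotheses.
\begin{itemize}
\item[(I)] $d\le2$, each $g_i$ is strictly positive, each $k_i$ is non-negative, and for some $c_*>0$ we have $k_i(x,y)\ge c_*$ whenever $|x-y|\le c_*$.
\item[(II)] $d$ is arbitrary, and $g_i(u,z)$ depends only on $u_i$ and $z$.
\end{itemize}

\begin{thm}\label{thm:spde}
Assume (I) or (II). Then two solutions of (\ref{spde}) with the same noise and the same initial condition are indistinguishable.
\end{thm}

\begin{remark}
(a) Case (I) covers (\ref{motiv}) on the line and in the plane, for all locally Lipschitz $b_i$ and $\gamma_i>0$. Case (II) seems to be new even for one population.

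(b) In case (II) the rates may vanish. Take $k_i\equiv1$, $\int\rho=1$ and solutions that are constant in space. This gives pathwise uniqueness for $dX_i=b_i(X)dt+g_i(X)\sqrt{X_i}\,dB_i$ with arbitrary locally Lipschitz $b_i$ and $g_i$.

(c) We do not treat pointwise interaction between types when $d\ge3$, unbounded solutions, or unbounded kernels $k_i$.
\end{remark}

Without the spatial variable we can go further, and let the square root enter every entry of the diffusion matrix. Let $D\subset\IR^n$ be a Borel set and $B$ an $m$-dimensional Brownian motion. Consider continuous $D$-valued solutions of
\begin{equation}\label{sde}
dX=b(X)\,dt+\sigma(X)\,dB,\qquad b:D\to\IR^n,\quad\sigma:D\to\IR^{n\times m}.
\end{equation}
Write ${\cal L}h=b\cdot\nabla h+\frac12\,{\rm tr}(\sigma\sigma^T\nabla^2h)$. We call $x_0\in D$ \emph{regular} if there are an open ball $U$ centered at $x_0$ and finitely many (possibly no) triples $(h_j,\nu_j,g_j)$ as follows. We require $h_j\in C^3(U)$, $h_j(x_0)=0$, $h_j\ge0$ on $D\cap U$, $\nu_j\in[\frac12,1]$, $g_j:D\cap U\to\IR^m$, and:
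\begin{itemize}
\item[(R1)] $\sigma^T\nabla h_j=h_j^{\nu_j}g_j$ on $D\cap U$.
\item[(R2)] $b$, $\sigma$ and the $g_j$ are Lipschitz on $D\cap U$ for the metric $\varrho$ given by
\[
\varrho(x,y)^2=|x-y|^2+\sum_j\big|h_j(x)^{\nu_j}-h_j(y)^{\nu_j}\big|^2 .
\]
\item[(R3)] For each $j$, either $g_j(x_0)\ne0$ or ${\cal L}h_j(x_0)>0$.
\end{itemize}
The $h_j$ describe the faces of $D$ that meet at $x_0$, and the main case is $\nu_j=\frac12$. With no faces the definition asks for Lipschitz coefficients near $x_0$.

\begin{thm}\label{thm:sde}
If every point of $D$ is regular, then pathwise uniqueness holds for $D$-valued solutions of (\ref{sde}).
\end{thm}

No lower bound is placed on the size of the inward drift, so the solution may hit faces and corners.

\begin{cor}\label{cor}
Let $b$ be locally Lipschitz, and let $\gamma_i$ and $\gamma_{ij}=\gamma_{ji}$ be locally Lipschitz and strictly positive. Pathwise uniqueness holds for each of the following equations.
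\begin{itemize}
\item[(a)] Equation (\ref{smc}). More generally, the catalytic network
\[
dX_i=b_i(X)\,dt+\sqrt{\gamma_i(X)\pi_i(X)X_i}\;dB_i,\qquad X\in\IR_+^n,
\]
where each $\pi_i$ is either $1$ or a sum of some of the coordinates, provided that $b_i(x)>0$ whenever $x_i=\pi_i(x)=0$.
\item[(b)] The Wright--Fisher equation on $\{x\in\IR_+^n:\sum x_i=1\}$,
\[
dX_i=b_i(X)\,dt+\sum_{j\ne i}\sqrt{\gamma_{ij}(X)X_iX_j}\;dB_{ij},\qquad B_{ji}=-B_{ij},
\]
where the $B_{ij}$, $i<j$, are independent Brownian motions.
\item[(c)] Equation (\ref{ball}), for every $c\ge0$ and in every dimension.
\item[(d)] Equation (\ref{wishart}), for every $\mu>n-1$, if $X_0$ has distinct eigenvalues.
\end{itemize}
\end{cor}

\begin{remark}
(a) Whenever weak solutions exist, these results give strong solutions by \cite{YW71}.

(b) Condition (R3) cannot be dropped: the equation $dX=\sqrt X\,dt$ on $\IR_+$ satisfies (R1) and (R2). Nor can ``Lipschitz'' in (R2) be replaced by ``H\"older''. For $0<\nu<1$ the equation $dX=|X|^\nu dB$ in $\IR^3$, started at $0$, is solved both by $0$ and by a time change of Brownian motion.
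\end{remark}

We now describe the proofs. Let $u$ and $u'$ be corresponding components of two solutions, and put $v=u-u'$. The Yamada--Watanabe argument smooths the corner of $|v|$ on a shrinking interval and shows that the local time of $v$ at $0$ vanishes. If the branching rates of the two solutions differ by $\delta$, then $v$ has noise of size $\delta\sqrt u$ at $v=0$, and one can only hope to estimate the local time. We smooth the corner on a cone instead, using the convex function
\[
\sqrt{(u-u')^2+\kappa^2(u+u')^2}.
\]
Its It\^o correction is at most of order $\kappa+\delta^2/\kappa$, uniformly up to the boundary (Lemma \ref{lem:key}). Optimizing in $\kappa$ bounds the $L^1$ norm of $v$ by a multiple of the $L^2$ norm of $\delta$.

It remains to pass from $L^1$ back to $L^2$. A bound on $|v|$ also bounds its quadratic variation, and this controls $\sqrt u-\sqrt{u'}$. For (\ref{sde}) a stopping argument then closes the estimate. For (\ref{spde}) we use moments of order less than one, as in the stochastic Gronwall lemma \cite{Sch13}, together with smoothing by the heat semigroup. The smoothing loses a logarithm when $d=2$, which an iteration of Osgood type just absorbs.

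Section \ref{s:aux} contains the basic inequality, and Theorem \ref{thm:sde} is proved in Section \ref{s:sde}. In Section \ref{s:spde} we derive Theorem \ref{thm:spde} from Proposition \ref{prop}, which is proved in Section \ref{s:prop}. The Appendix verifies Corollary \ref{cor}.

\section{Some auxiliary results}\label{s:aux}

For $u,u'\ge0$ and $\kappa,\eta>0$ put
\[
v=u-u',\qquad s=u+u',\qquad w=s+\eta,\qquad
\phi=\sqrt{v^2+\kappa^2w^2},\qquad\chi=\frac{v^2}{w}.
\]
Both $\phi$ and $\chi$ are smooth convex functions of $(u,u')\in\IR_+^2$, and
\begin{equation}\label{phibnd}
|v|\le\phi\le|v|+\kappa w,\qquad|\partial_v\phi|\le1,\qquad0\le\partial_s\phi\le\kappa,\qquad0\le\partial_\kappa\phi\le w .
\end{equation}
Suppose that $u$ and $u'$ are semimartingales with martingale parts $\int\alpha\cdot dB$ and $\int\beta\cdot dB$. The second order terms in It\^o's formula for $\phi$ and $\chi$ are then
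\begin{equation}\label{Gamma}
\Gamma\phi=\frac{\kappa^2\Lambda}{2\phi^3},\qquad\Gamma\chi=\frac{\Lambda}{w^3},\qquad\text{where }\Lambda=|w(\alpha-\beta)-v(\alpha+\beta)|^2 .
\end{equation}

\begin{lemma}\label{lem:key}
Let $G,\delta\ge0$. Assume that $\alpha=\beta=0$ if $s=0$, and that for $s>0$
\begin{equation}\label{ab}
|\alpha+\beta|\le G\sqrt s,\qquad|\alpha-\beta|\le G\frac{|v|}{\sqrt s}+\delta\sqrt s .
\end{equation}
Then
\[
\Gamma\phi\le4G^2\Big(1\wedge\frac{\kappa w}{s}\Big)1_{\{s>0\}}+\frac{\delta^2}{\kappa},\qquad
\Gamma\chi\le8G^2\frac{v^2}{sw}1_{\{s>0\}}+2\delta^2 .
\]
In particular $\Gamma\phi$ is bounded uniformly in $\eta$, and $\limsup_{\eta\to0}\Gamma\phi\le4G^2\kappa+\delta^2/\kappa$.
\end{lemma}

\begin{proof}
We may assume $s>0$. Since $s\le w$, (\ref{ab}) gives $\sqrt\Lambda\le2Gw|v|s^{-1/2}+\delta w^{3/2}$. Hence
\[
\Lambda\le8G^2w^2v^2/s+2\delta^2w^3 ,
\]
which is the bound on $\Gamma\chi$. Next, $\kappa w\le\phi$ and $|v|\le\phi\wedge s$. Therefore $\kappa^2w^3/\phi^3\le1/\kappa$, and
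\[
\frac{\kappa^2w^2v^2}{s\phi^3}\le\frac{\kappa^2w^2|v|}{\phi^3}\le1,\qquad
\frac{\kappa^2w^2v^2}{s\phi^3}=\frac{\kappa w}{s}\cdot\frac{\kappa wv^2}{\phi^3}\le\frac{\kappa w}{s}.
\]
These give the bound on $\Gamma\phi$.
\end{proof}

\begin{lemma}\label{lem:power}
Let $\nu\in[\frac12,1]$, and assume that $u,u'\le1$ or that $\nu=\frac12$. Then $|u^\nu-u'^\nu|^2\le2v^2/s$ for $s>0$. If $\alpha=u^\nu g$ and $\beta=u'^\nu g'$ with $|g|,|g'|\le G_0$, then the hypotheses of Lemma \ref{lem:key} hold with $G=\sqrt2\,G_0$ and $\delta=|g-g'|$.
\end{lemma}

\begin{proof}
If $u\ge u'$ and $u>0$, then $u^\nu-u'^\nu\le(u-u')u^{\nu-1}\le|v|u^{-1/2}$ and $u\ge s/2$. This gives the first claim. For the second, use $u^\nu+u'^\nu\le\sqrt u+\sqrt{u'}\le\sqrt{2s}$ and
\begin{equation}\label{split}
\alpha-\beta=(u^\nu-u'^\nu)g+u'^\nu(g-g').
\end{equation}
\end{proof}

We recall Lenglart's inequality \cite[Proposition IV.4.7]{RY99}. Let $Z\ge0$ be continuous and adapted, and let $R\ge0$ be continuous, adapted and non-decreasing. If $\IE(Z_\tau|{\cal F}_0)\le\IE(R_\tau|{\cal F}_0)$ for all bounded stopping times $\tau$, then $\IE\sup Z^q\le\frac{2-q}{1-q}\IE R_\infty^q$ for $0<q<1$.

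\begin{lemma}\label{lem:leng}
Let $0<q<1$, and let all local martingales below be continuous and start at $0$.

(a) If $M$ is a real local martingale and $M\ge-R$, with $R$ as above, then
\[
\IE\sup|M|^q+\IE\la M\ra_\infty^{q/2}\le C_q\IE R_\infty^q .
\]

(b) If $N$ is a Hilbert space valued local martingale with scalar bracket $\la N\ra$, then $\IE\sup\|N\|^q\le C_q\IE\la N\ra_\infty^{q/2}$.
\end{lemma}

\begin{proof}
For (a), apply Lenglart's inequality to $Z=R+M$, and then the Burkholder--Davis--Gundy inequality. For (b), apply it to $Z=\|N\|^2$ and $R=\la N\ra$, with exponent $q/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:sde}}\label{s:sde}

The theorem follows from a local statement.

\begin{lemma}\label{lem:local}
Every regular point $x_0$ lies in an open ball $U_0$ with the following property. There is no pair of solutions $X,Y$, driven by the same Brownian motion, such that almost surely $X_0=Y_0\in U_0$ and $\inf\{t:X_t\ne Y_t\}=0$.
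\end{lemma}

To see this, let $X,Y$ be solutions with $X_0=Y_0$, and let $T=\inf\{t:X_t\ne Y_t\}$. This is a stopping time, and $X_T=Y_T$ on $\{T<\infty\}$. Countably many of the balls $U_0$ cover $D$. If $\IP(T<\infty)>0$, then for one of them the event $\{T<\infty,\ X_T\in U_0\}\in{\cal F}_T$ has positive probability. Conditioned on this event, the pair $(X_{T+\cdot},Y_{T+\cdot})$ contradicts the lemma.

\medskip
\noindent PROOF OF LEMMA \ref{lem:local}.
Put $\lambda_j={\cal L}h_j$. After shrinking $U$ we may assume that $h_j\le1$ and that $h_j$ has bounded derivatives up to order three. Then $b,\sigma,g_j,\lambda_j$ are bounded, continuous and $\varrho$-Lipschitz on $D\cap U$. By (R3), and a further shrinking, there is a $c>0$ such that for each $j$ one of the following holds throughout $D\cap U$:
\[
{\rm(N)}\quad|g_j|\ge c;\qquad\qquad{\rm(D)}\quad\lambda_j\ge c\ \text{ and }\ 16|g_j|^2\le c .
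\]
The constants $C$ below depend only on the coefficients in $U$.

Let $\theta\in(0,1)$, to be chosen at the end. Let $U_0$ be an open ball centered at $x_0$, with closure in $U$, on which all $h_j\le\theta$. Suppose that $X,Y$ is a pair of the kind excluded by the lemma. Let $\tau_0>0$ be the first time that $X$ or $Y$ leaves $U_0$. For $\epsilon>0$ set
\[
\tau_\epsilon=\inf\{t:|X_t-Y_t|\ge\epsilon\},\qquad\tau=\theta\wedge\tau_0\wedge\tau_\epsilon,\qquad Q=\IE\int_0^\tau\varrho_t^2\,dt<\infty,
\]
where $\varrho_t=\varrho(X_t,Y_t)$. We will show that $Q\le C\theta\epsilon^2$.

Fix $j$ and omit it from the notation. The processes $u=h(X)$ and $u'=h(Y)$ satisfy, up to time $\tau$,
\[
du=\lambda(X)\,dt+\alpha\cdot dB,\qquad du'=\lambda(Y)\,dt+\beta\cdot dB,
\]
with $\alpha=u^\nu g(X)$ and $\beta=u'^\nu g(Y)$ by (R1). On $[0,\tau]$ we have $u,u'\le\theta$ and $|v|\le C\epsilon$, and $v_0=0$. By Lemma \ref{lem:power}, we may apply Lemma \ref{lem:key} with $\delta\le C\varrho_t$.

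Apply It\^o's formula to $\phi$ with a constant $\kappa$, take expectations, and let $\eta\to0$. By (\ref{phibnd}) and Lemma \ref{lem:key},
\[
\IE|v_\tau|\le2\kappa\theta+C\,\IE\int_0^\tau\Big(\varrho_t+\kappa+\frac{\varrho_t^2}{\kappa}\Big)dt
\le C\Big(\kappa\theta+\sqrt{\theta Q}+\frac Q\kappa\Big).
\]
Taking the infimum over $\kappa>0$ gives
\begin{equation}\label{L1}
\IE|v_\tau|\le C\sqrt{\theta Q}.
\end{equation}

We now estimate $\IE\int_0^\tau|u^\nu-u'^\nu|^2dt$. Suppose first that (N) holds. It\^o's formula for $v^2$, the bound $|v|\le C\epsilon$ and (\ref{L1}) show that
\[
\IE\int_0^\tau|\alpha-\beta|^2dt=\IE v_\tau^2-2\,\IE\int_0^\tau v\,\big(\lambda(X)-\lambda(Y)\big)\,dt\le C\epsilon\sqrt{\theta Q}.
\]
Since $u'^{2\nu}\le\theta$, (\ref{split}) gives $c^2|u^\nu-u'^\nu|^2\le2|\alpha-\beta|^2+C\theta\varrho_t^2$. Hence
\begin{equation}\label{hell}
\IE\int_0^\tau|u^\nu-u'^\nu|^2dt\le C\epsilon\sqrt{\theta Q}+C\theta Q .
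\end{equation}

Suppose next that (D) holds, so that we may take $8G^2\le c$. By Lemma \ref{lem:key} the drift of $\chi$ is at most
\[
C\varrho_t\frac{|v|}{w}-2c\frac{v^2}{w^2}+c\frac{v^2}{sw}1_{\{s>0\}}+C\varrho_t^2 .
\]
This expression is bounded uniformly in $\eta$. As $\eta\to0$ it converges to
\[
\Big(C\varrho_t\frac{|v|}{s}-c\frac{v^2}{s^2}\Big)1_{\{s>0\}}+C\varrho_t^2\le C'\varrho_t^2 .
\]
As $\chi=0$ at time zero, we get $\IE\big[(v^2/s)1_{\{s>0\}}\big]\le CQ$ at time $t\wedge\tau$, for every $t$. Integrate over $t\le\theta$ and use Lemma \ref{lem:power}. This proves (\ref{hell}) in case (D) also.

Sum (\ref{hell}) over $j$ and use $\int_0^\tau|X-Y|^2dt\le\theta\epsilon^2$. We obtain
\[
Q\le\theta\epsilon^2+C\epsilon\sqrt{\theta Q}+C\theta Q\le(1+C^2)\theta\epsilon^2+\Big(\frac14+C\theta\Big)Q .
\]
So $Q\le C\theta\epsilon^2$ once $\theta$ is small. By (\ref{sde}) and (R2),
\[
\epsilon^2\,\IP(\tau_\epsilon\le\theta\wedge\tau_0)\le\IE|X_\tau-Y_\tau|^2\le CQ\le C\theta\epsilon^2 .
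\]
By assumption $\tau_\epsilon\downarrow0$ a.s.\ as $\epsilon\downarrow0$, so the probability on the left tends to one. Thus $1\le C\theta$, with $C$ independent of $\theta$ and of the pair $X,Y$. For small $\theta$ this is a contradiction.
\hfill$\Box$

\section{Proof of Theorem \ref{thm:spde}}\label{s:spde}

Let $u$ and $u'$ be two solutions with the same noise and initial condition. Set
\[
v=u-u',\qquad H_i=\big|\sqrt{u_i}-\sqrt{u_i'}\big|,\qquad H=\sum_iH_i,
\]
\[
\alpha_i=g_i(u,\rho*u)\sqrt{u_i},\qquad\beta_i=g_i(u',\rho*u')\sqrt{u_i'}.
\]
We abbreviate the coefficients evaluated along $u$ by $b_i,g_i$, and along $u'$ by $b_i',g_i'$. Let
\[
T_K=\inf\{t:\|u_t\|_\infty+\|u'_t\|_\infty\ge K\}.
\]
Since $T_K\uparrow\infty$, it suffices to show that $v=0$ on $[0,T_K)$ for a fixed $K$. From now on constants may depend on $K$, $d$, $n$ and the coefficients and kernels of the equation, but on nothing else.

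Define
\[
\Theta=|v|+|\rho*v|\quad\text{under (I)},\qquad\qquad\Theta=|\rho*v|\quad\text{under (II)}.
\]
Before time $T_K$, the quadruple $(u_i,u_i',\alpha_i,\beta_i)$ satisfies the hypotheses of Lemma \ref{lem:key} with
\begin{equation}\label{Gdelta}
G=C,\qquad\delta=C\Theta .
\end{equation}
Under (I) this is Lemma \ref{lem:power}. Under (II) we have $|g_i-g_i'|\le C(|v_i|+\Theta)$. The extra term is absorbed in $G$, because $|v_i|\sqrt s\le C|v_i|/\sqrt s$ for $s=u_i+u_i'\le K$.

We work on small parabolic cells. For $\ell\in(0,1]$, $z\in\ell\IZ^d$ and $j\ge0$, let
\[
\Box_z=z+[0,\ell)^d,\qquad\psi_z(x)=\ell^{-d}\exp\Big(-\sqrt{1+|x-z|^2/\ell^2}\Big),
\]
\[
t_j=j\ell^2,\qquad I_j=[t_j,t_{j+1}]\cap[0,T_K).
\]
Write $\la f,\psi\ra=\int f\psi\,dx$ and $\bar f(z)=\ell^{-d}\int_{\Box_z}f\,dx$. Then $\la1,\psi_z\ra\le C$ and $|\Delta\psi_z|\le C\ell^{-2}\psi_z$, and $\bar f(z)\le C\la f,\psi_z\ra$ for $f\ge0$. Set
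\[
V_{j,z}=\sup_{t\in I_j}\la|v_t|,\psi_z\ra,\qquad
A_{j,z}=\Big(\int_{I_j}\bar H_t(z)^2dt\Big)^{1/2},\qquad
Q_{j,z}=\Big(\int_{I_j}\la\Theta_t^2,\psi_z\ra dt\Big)^{1/2}.
\]
These are taken to be $0$ if $I_j$ is empty or $j=-1$. Under (II) the quantity $A_{j,z}$ is not needed, and we redefine it to be $0$. Finally let
\[
q=\frac{d+1}{d+2},\qquad f_j=\sup_z\IE(V_{j,z}+A_{j,z})^q<\infty .
\]

The following key estimate is proved in Section \ref{s:prop}.

\begin{propn}\label{prop}
There are $\ell_0>0$ and $C$ such that for all $\ell\le\ell_0$, $j\ge0$ and $z\in\ell\IZ^d$,
\[
\IE(V_{j,z}+A_{j,z})^q\le C\,\IE V_{j-1,z}^q+C\,\IE Q_{j,z}^q .
\]
\end{propn}

The next two lemmas bound $\IE Q_{j,z}^q$. We put $\omega_{yz}=e^{-|y-z|/(2\ell)}$, so that $\sum_{y\in\ell\IZ^d}\omega_{yz}^q\le C$. We repeatedly use the subadditivity of $x\mapsto x^q$.

\begin{lemma}\label{lem:nonlocal}
Let $Y_{j,z}=\ell\sup\{|\rho*v_t(x)|:t\in I_j,\ x\in\Box_z\}$. Then
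\[
\IE Y_{j,z}^q+\IE\Big(\int_{I_j}\la|\rho*v_t|^2,\psi_z\ra dt\Big)^{q/2}\le C\ell^{1/(d+2)}f_j .
\]
\end{lemma}

\begin{proof}
As $\rho$ is bounded with compact support, $Y_{j,z}\le C\ell^{d+1}\sum_{|y-z|\le C}V_{j,y}$. The sum has at most $C\ell^{-d}$ terms. So $\IE Y_{j,z}^q\le C\ell^{(d+1)q-d}f_j$, and $(d+1)q-d=1/(d+2)$. The square root of the time integral is at most $C\sum_y\omega_{yz}Y_{j,y}$, which gives the second bound.
\end{proof}

\begin{lemma}\label{lem:smooth}
Under (I), for every $L\ge1$,
\[
\IE\Big(\int_{I_j}\la|v_t|^2,\psi_z\ra dt\Big)^{q/2}\le C(\ell^2L)^{q/2}(f_{j-1}+f_j)+Ce^{-qL/2}.
\]
\end{lemma}

\begin{proof}
For bounded $f\ge0$ let $[f]_z=\sum_y\omega_{yz}\bar f(y)$. We first show that
\begin{equation}\label{heat}
\int_0^{\ell^2}\la(S^i_tf)^2,\psi_z\ra\,dt\le C\ell^2L\,[f]_z^2+Ce^{-L}\|f\|_\infty^2 .
\end{equation}
We have $p_t^2=(4\pi t)^{-d/2}p_{t/2}$, and $S^i_{t/2}\psi_z\le C\psi_z$ for $t\le\ell^2$. So Minkowski's inequality gives, for $t\le\ell^2$,
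\begin{align*}
\la(S^i_tf)^2,\psi_z\ra^{1/2}&\le\int f(y)\,\la p_{a_it}(\cdot-y)^2,\psi_z\ra^{1/2}dy\\
&\le Ct^{-d/4}\int f\,\psi_z^{1/2}\,dy\le C(\ell^2/t)^{d/4}[f]_z .
\end{align*}
Since $d\le2$, the integrand in (\ref{heat}) is at most $C\ell^2t^{-1}[f]_z^2$. We use this bound for $t>e^{-L}$, and the bound $C\|f\|_\infty^2$ for $t\le e^{-L}$. This proves (\ref{heat}).

Let $F=H+|\rho*v|$. Before time $T_K$ we have $|v|\le CH$, and therefore
\[
|\alpha_i-\beta_i|+|b_i-b_i'|\le CF,\qquad F\le C .
\]
By (\ref{mild}), for $t\in I_j$ we can write $v_i(t,x)=(J_1+J_2+J_3)(t,x)$, where
\begin{align*}
J_1&=1_{\{t_j<T_K\}}S^i_{t-t_j}v_i(t_j)(x),\\
J_2&=\int_{t_j}^t1_{\{r<T_K\}}S^i_{t-r}(b_i-b_i')_r(x)\,dr,\\
J_3&=\int_{t_j}^t\!\int1_{\{r<T_K\}}\,p_{a_i(t-r)}(x-y)(\alpha_i-\beta_i)(r,y)\,W_i(dy\,dr).
\end{align*}
Let $\|\cdot\|$ be the norm of ${\cal H}=L^2([t_j,t_{j+1}]\times\IR^d,\ dt\,\psi_z(x)dx)$. By (\ref{heat}),
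\[
\|J_1\|^2\le C\ell^2L\Big(\sum_y\omega_{yz}V_{j-1,y}\Big)^2+Ce^{-L}.
\]
Replacing the upper limit $t$ in $J_3$ by $t\wedge t'$ defines a continuous ${\cal H}$-valued martingale $N_{t'}$, $t'\in[t_j,t_{j+1}]$, with terminal value $J_3$. We use Cauchy--Schwarz for $J_2$ and (\ref{knorm}) for $N$, and then (\ref{heat}). This gives
\begin{align*}
\|J_2\|^2+\la N\ra_{t_{j+1}}&\le C\int_{I_j}\int_0^{\ell^2}\la(S^i_tF_r)^2,\psi_z\ra\,dt\,dr\\
&\le C\ell^2L\int_{I_j}[F_r]_z^2\,dr+Ce^{-L}\\
&\le C\ell^2L\Big(\sum_y\omega_{yz}(A_{j,y}+Y_{j,y})\Big)^2+Ce^{-L},
\end{align*}
where the last step is Minkowski's inequality. Raise these bounds to the power $q/2$ and take expectations. Lemmas \ref{lem:leng}(b) and \ref{lem:nonlocal} complete the proof.
\end{proof}

Combining Proposition \ref{prop} with the two lemmas, we have in both cases, for $\ell\le\ell_0$ and $L\ge1$,
\[
f_j\le Cf_{j-1}+C\big(\ell^{1/(d+2)}+(\ell^2L)^{q/2}\big)(f_{j-1}+f_j)+Ce^{-qL/2}.
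\]
Choose $c_0>0$ with $Cc_0^{q/2}\le\frac14$, and take $\ell^2=c_0/L$. For large $L$ the coefficient of $f_j$ on the right is at most $\frac12$. So there is a $c_1\ge2$, independent of $L$ and $j$, such that
\[
f_j\le c_1f_{j-1}+c_1e^{-qL/2}.
\]
Since $f_{-1}=0$, it follows that $f_j\le c_1^{j+2}e^{-qL/2}$.

Let $t_*=qc_0/(4\log c_1)$. If $t_j\le t_*$, then $j\le t_*L/c_0$, and hence
\begin{equation}\label{final}
f_j\le c_1^2e^{-qL/4}.
\end{equation}
Fix $t\le t_*$ and $x\in\IR^d$. For each $L$ choose $j$ and $z$ with $t\in[t_j,t_{j+1})$ and $x\in\Box_z$. As $v_t$ is continuous,
\[
|v(t,x)|1_{\{t<T_K\}}\le C\liminf_{L\to\infty}V_{j,z},
\]
where $L$ runs through the integers. By Fatou's lemma and (\ref{final}), the left side vanishes a.s. By continuity, $v=0$ on $[0,t_*]\cap[0,T_K)$ a.s.

The number $t_*$ depends only on $K$ and the equation. We may therefore repeat the argument from the times $t_*,2t_*,\dots$, and conclude that $v=0$ on $[0,T_K)$.
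\hfill$\Box$

\section{Proof of Proposition \ref{prop}}\label{s:prop}

Fix $j$ and $z$, and write $\psi=\psi_z$. We work on the event $\{t_j<T_K\}\in{\cal F}_{t_j}$, since $V_{j,z}=A_{j,z}=0$ off it. All processes below start at time $t_j$ and are stopped at the right endpoint of $I_j$.

We now let the parameter $\kappa$ grow with time. For $\epsilon>0$ define
\[
\kappa_t=\epsilon+V_{j-1,z}+\int_{t_j}^t\la|v_r|,\psi\ra\,dr+\sqrt{E_t},\qquad E_t=\int_{t_j}^t\la\Theta_r^2,\psi\ra\,dr .
\]
This process is continuous, adapted, bounded and non-decreasing. It satisfies $\kappa_{t_j}\ge\la|v_{t_j}|,\psi\ra$, and its final value $\kappa_*$ satisfies
\begin{equation}\label{kstar}
\kappa_*\le\epsilon+V_{j-1,z}+\ell^2V_{j,z}+Q_{j,z}.
\end{equation}

Fix $i$. Put $s=u_i+u_i'$ and $\phi^0=(v_i^2+\kappa_t^2s^2)^{1/2}$, and let
\[
\zeta=\frac{v_i(\alpha_i-\beta_i)+\kappa_t^2s(\alpha_i+\beta_i)}{\phi^0}\,1_{\{s>0\}}.
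\]
Choose $c_2$ so that $\frac{a_i}2|\Delta\psi|\le c_2\ell^{-2}\psi$, and let $e_t=\exp(-c_2(t-t_j)/\ell^2)\in[e^{-c_2},1]$. We claim that
\begin{equation}\label{ito}
0\le e_t\la\phi^0_t,\psi\ra\le C\kappa_t+M^i_t,\qquad\text{where }M^i_t=\int_{t_j}^t\!\int e_r\,\psi(x)\zeta(r,x)\,W_i(dx\,dr).
\end{equation}

To prove this, let $\Phi^m\ge0$ be a smooth approximate identity with compact support, and write $f^m=\Phi^m*f$. For each $x$ the process $u_i^m(t,x)$ is a semimartingale. Its drift is $\frac{a_i}2\Delta u_i^m+b_i^m$, and its martingale part is $\iint\Phi^m(x-y)\alpha_i(r,y)W_i(dy\,dr)$. The same holds for $u_i'^m$. Let $\phi^{m,\eta}$ be the function $\phi$ of Section \ref{s:aux} evaluated at $(u_i^m,u_i'^m)$, with parameters $\kappa_t$ and $\eta\in(0,1)$. Apply It\^o's formula to $e_t\phi^{m,\eta}(t,x)$ and integrate against $\psi$, using the stochastic Fubini theorem. We consider the resulting terms in turn.

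\emph{Laplacian.} By convexity of $\phi$,
\[
\partial_u\phi\,\Delta u_i^m+\partial_{u'}\phi\,\Delta u_i'^m\le\Delta\phi^{m,\eta}.
\]
After integration by parts these terms contribute at most $c_2\ell^{-2}e_r\la\phi^{m,\eta},\psi\ra\,dr$. This is cancelled by the derivative of $e_r$.

\emph{Drift and variation of $\kappa$.} By (\ref{phibnd}) these contribute at most
\[
C\la|v_r|+\Theta_r+\kappa_r,\psi\ra\,dr+C\,d\kappa_r .
\]

\emph{Second order term.} By (\ref{Gamma}) and (\ref{knorm}), its density at $(r,x)$ is at most
\[
\frac{\|k_i\|_\infty\kappa_r^2}{2\phi^{m,\eta}(x)^3}\Big(\int\Phi^m(x-y)\,\big|(s^m(x)+\eta)(\alpha_i-\beta_i)(y)-v_i^m(x)(\alpha_i+\beta_i)(y)\big|\,dy\Big)^2 .
\]
The solutions are continuous and bounded, and $\phi^{m,\eta}\ge\epsilon\eta$. So as $m\to\infty$ this expression converges boundedly to $\|k_i\|_\infty\Gamma\phi$, evaluated at $(u_i,u_i',\alpha_i,\beta_i)(r,x)$. Now let $\eta\to0$. By Lemma \ref{lem:key} and (\ref{Gdelta}), the limiting contribution is at most $C\la\kappa_r+\Theta_r^2/\kappa_r,\psi\ra\,dr$.

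\emph{Martingale term.} Its integrand is
\[
e_r\big[(\psi\,\partial_v\phi^{m,\eta})^m(\alpha_i-\beta_i)+(\psi\,\partial_s\phi^{m,\eta})^m(\alpha_i+\beta_i)\big].
\]
This is dominated by a multiple of $\psi$. It converges pointwise to $e_r\psi\zeta$ as $m\to\infty$ and then $\eta\to0$, because $\alpha_i=\beta_i=0$ where $s=0$. By (\ref{knorm}) the martingales converge to $M^i$, uniformly in probability.

The initial value satisfies $\la\phi^0_{t_j},\psi\ra\le C\kappa_{t_j}$. Collecting the terms, we find
\[
e_t\la\phi^0_t,\psi\ra\le M^i_t+C\kappa_t+C\int_{t_j}^t\la|v_r|+\Theta_r,\psi\ra\,dr+C\int_{t_j}^t\frac{dE_r}{\kappa_r}.
\]
Here $\int_{t_j}^t\la\Theta_r,\psi\ra dr\le C\sqrt{E_t}$ by Cauchy--Schwarz. Also $\int_{t_j}^tdE_r/\kappa_r\le2\sqrt{E_t}$, because $\kappa_r\ge\sqrt{E_r}$. This proves (\ref{ito}).

Since $|v_i|\le\phi^0$, (\ref{ito}) and Lemma \ref{lem:leng}(a) give
\begin{equation}\label{VM}
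\IE V_{j,z}^q+\sum_i\IE\la M^i\ra_\infty^{q/2}\le C\,\IE\kappa_*^q .
\end{equation}

Under (I) we must also bound $A_{j,z}$. The point is that $\zeta$ is non-negative up to a small error, so there is no spatial cancellation in $\la M^i\ra$. By (\ref{split}), where $s>0$,
\[
\zeta=g_iH_i\frac{|v_i|}{\phi^0}+\frac{v_i}{\phi^0}\sqrt{u_i'}\,(g_i-g_i')+\frac{\kappa_t^2s}{\phi^0}(\alpha_i+\beta_i).
\]
Since $H_i\le|v_i|/\sqrt s$ and $\phi^0-|v_i|\le\kappa_ts$, we have $H_i(1-|v_i|/\phi^0)\le\kappa_t\sqrt s$. Therefore
\[
|\zeta-g_iH_i|\le C(\kappa_t+\Theta).
\]
Before time $T_K$ the function $g_i$ is bounded below by a positive constant. The kernel $k_i$ is non-negative, and $k_i\ge c_*$ on $\Box_z\times\Box_z$ if $\ell\sqrt d\le c_*$. For such $\ell$, the triangle inequality for the seminorm $\|\cdot\|_{k_i}$ and (\ref{knorm}) give
\[
\bar H_i(z)\le C\|\psi g_iH_i\|_{k_i}\le C\|\psi\zeta\|_{k_i}+C\kappa_t+C\la\Theta^2,\psi\ra^{1/2}.
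\]
Take the norm in $L^2(I_j)$ and sum over $i$. We obtain
\[
A_{j,z}\le C\sum_i\la M^i\ra_\infty^{1/2}+C\kappa_* .
\]

In both cases, then, (\ref{VM}) gives $\IE(V_{j,z}+A_{j,z})^q\le C\,\IE\kappa_*^q$. Insert (\ref{kstar}) and let $\epsilon\to0$. For small $\ell$ the term $C\ell^{2q}\IE V_{j,z}^q$ can be absorbed on the left side, and the proposition follows.
\hfill$\Box$

\section{Appendix (Proof of Corollary \ref{cor})}

We check that every point $x_0$ of the state space is regular, taking $\nu_j=\frac12$ throughout.

\medskip
\noindent(a), (b). Take $h_j(x)=x_j$ for each $j$ such that the $j$th coordinate of $x_0$ vanishes. The square roots of the other coordinates are Lipschitz near $x_0$. So every locally Lipschitz function of $(\sqrt{x_1},\dots,\sqrt{x_n})$ is $\varrho$-Lipschitz near $x_0$. This applies to $\sqrt{\pi_i}$, which is either $1$ or the Euclidean norm of part of this vector, and hence to $b$ and $\sigma$.

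In (a), (R1) holds with $g_j=\sqrt{\gamma_j\pi_j}\,e_j$, where $e_j$ is the $j$th unit vector. Since ${\cal L}h_j=b_j$, the hypothesis on $b$ is exactly (R3). In (b), the non-trivial entries of $g_j$ are $\pm\sqrt{\gamma_{ij}x_i}$ for $i\ne j$. They do not all vanish at $x_0$, because the coordinates sum to one. In both cases $g_j$ is $\varrho$-Lipschitz near $x_0$.

\medskip
\noindent(c). The coefficients are smooth in the open ball. At a boundary point take $h(x)=1-|x|^2$. Then $\sigma=\sqrt{2h}\,I$, and (R1)--(R3) hold with $g(x)=-2\sqrt2\,x$.

\medskip
\noindent(d). Let $D$ be the set of non-negative definite matrices of rank at least $n-1$, viewed as a subset of the symmetric matrices. If $X_0$ has distinct eigenvalues, then the eigenvalues of any solution of (\ref{wishart}) remain distinct for all time \cite{B91,GM13}. So every solution stays in $D$.

The coefficients are smooth near a non-singular $x_0$. Near a singular $x_0\in D$ the smallest eigenvalue $h(x)$ is simple. Hence $h(x)$ and its eigenprojection $P(x)$ are smooth, and $\nabla h=P$. The matrix $\sqrt x-\sqrt{h(x)}\,P(x)$ is also smooth, being a contour integral around the other eigenvalues. Thus $\sigma(x):\xi\mapsto\sqrt x\,\xi+\xi^T\sqrt x$ is $\varrho$-Lipschitz near $x_0$. Finally
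\[
\sigma^T\nabla h=2\sqrt x\,P=2\sqrt h\,P,
\]
so (R1)--(R3) hold with $g=2P\ne0$.
\hfill$\Box$

\end{document}
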